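\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[capitalize,nameinlink]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{observation}{Observation}[section]
\crefname{observation}{Observation}{Observations}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\agr}{\operatorname{agr}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}

\title{The Query Complexity of Property Testing in Planar Graphs of Unbounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study property testing of planar graphs in the adjacency list model, with no bound on the maximum degree. If the degree is bounded, then every property is testable with a constant number of queries. If it is not, then $\poly\log n$ queries were known to suffice for forests and outerplanar graphs, and the planar case was open. We settle this case. The hardest properties of planar graphs have query complexity $n/\log^{(\Theta(1/\epsilon))} n$, where $\log^{(j)}$ is the $j$-times iterated logarithm, so every property is testable with $o(n)$ queries, but only barely. The upper bound holds in every proper minor-closed class, and the lower bound holds for 2-outerplanar graphs. We also prove that a minor-free graph of arbitrary degree is determined up to $\epsilon n$ edges by its constant-radius neighborhoods, and that isomorphism of such graphs is testable with $n^{1-\Omega_\epsilon(1)}$ queries and requires $n^{1/2-o(1)}$. Our algorithms separate the vertices by degree and group the low-degree pieces according to their high-degree neighbors.
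\end{abstract}

\section{Introduction}

We work in the \emph{adjacency list} model of property testing~\cite{PR02}, also called the sparse graph model. The input is a simple graph $G=(V,E)$ with $V=\{1,\ldots,n\}$. An algorithm knows $n$ and may ask two kinds of queries: (i) the degree of a vertex $v$, and (ii) the $i$th neighbor of a vertex $v$. Degrees can be as large as $n-1$.

An \emph{alignment} of two graphs $G$ and $G'$ is an injective map $\psi$ from a subset of $V(G)$ to $V(G')$. If $uv$ is an edge of $G$ and $\psi(u)\psi(v)$ is an edge of $G'$, then both edges are \emph{preserved}. The distance $\dist(G,G')$ is the minimum, over all alignments, of the number of edges in the two graphs that are not preserved. Adding isolated vertices does not change the distance. For graphs of the same order, it is the number of edge insertions and deletions needed to make them isomorphic. In particular, it obeys the triangle inequality.

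A \emph{property} $\cP$ is a set of graphs closed under isomorphism. An $n$-vertex graph $G$ is \emph{$\epsilon$-far} from $\cP$ if $\dist(G,G')>\epsilon n$ for every $n$-vertex graph $G'\in\cP$. An \emph{$\epsilon$-tester} for $\cP$ on a graph class $\cG$ is a randomized algorithm whose input is promised to lie in $\cG$. With probability at least $2/3$, it must accept if $G\in\cP$ and reject if $G$ is $\epsilon$-far from $\cP$. An $\epsilon$-tester for \emph{isomorphism} has query access to two $n$-vertex graphs in $\cG$ and distinguishes distance zero from distance greater than $\epsilon n$ with the same probability.

\paragraph{Complexity measure.}
The cost of an algorithm is its worst-case number of queries. Since properties are arbitrary, computation is free. We regard $\epsilon\in(0,1)$ and $\cG$ as fixed, and ``sufficiently large $n$'' may depend on both. Logarithms are binary, $\log^{(0)}n=n$, and $\log^{(j+1)}n=\log\log^{(j)}n$.

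\subsection{Prior work}

Planar graphs are well understood in the \emph{bounded-degree} model of Goldreich and Ron~\cite{GR02}. Benjamini, Schramm, and Shapira~\cite{BSS10} showed that minor-closed properties are testable with a constant number of queries, and partition oracles~\cite{HKNO09,LR15,KSS21} turned their result into a general method. Newman and Sohler~\cite{NS13} then proved two statements for bounded-degree planar graphs, and more generally for hyperfinite graphs. The first is algorithmic: \emph{every} property is testable with a constant number of queries. The second is combinatorial: the distribution of constant-radius neighborhoods determines the graph up to $\epsilon n$ edges. Basu, Kumar, and Seshadhri~\cite{BKS22} found that the optimal constant for planar graphs is $\exp(\Theta(\epsilon^{-2}))$, and that isomorphism to a fixed graph is a hardest property.

Much less is known without a degree bound. Kusumoto and Yoshida~\cite{KY14} showed that isomorphism, and every other property, of \emph{forests} is testable with $\poly\log n$ queries, and that isomorphism needs $\Omega(\sqrt{\log n})$ queries. Babu, Khoury, and Newman~\cite{BKN16} extended the upper bound to \emph{outerplanar} graphs and the slightly more general $k$-edge-outerplanar graphs. They also proved that two outerplanar graphs with the same constant-radius neighborhoods are close.

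These works leave both statements open for planar graphs. As far as we know, there was no $o(n)$ upper bound for testing arbitrary properties of planar graphs, and no lower bound that excluded $\poly\log n$.

\subsection{Our contribution}

We determine what happens to the two statements of Newman and Sohler when the degree bound is dropped.

\paragraph{Minor-closed classes.}
Throughout the paper, $\cG$ is a minor-closed class other than the class of all graphs. Examples are the planar graphs and the graphs of genus at most $g$. By a theorem of Mader~\cite{Mad67}, there is an integer $a\geq 1$ such that every graph in $\cG$ is \emph{$a$-degenerate}: each of its nonempty subgraphs has a vertex of degree at most $a$. Such a graph has an orientation with outdegree at most $a$, and hence at most $an$ edges.

\paragraph{Arbitrary properties.}
Our first result is that the input can be learned approximately with a sublinear number of queries.

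\begin{restatable}{theorem}{thmupper}\label{thm:upper}
There is a constant $C=C(\cG)$ such that, for every $\epsilon$ and all sufficiently large $n$, every property has an $\epsilon$-tester on $\cG$ with at most $n/\log^{(\lceil C/\epsilon\rceil)}n$ queries. In fact, this many queries suffice to output a graph $\hat G$ such that $\dist(G,\hat G)\leq\epsilon n/3$ with probability at least $2/3$.
\end{restatable}

The proof adapts the framework that Chang~\cite{Cha18} developed for computing diameter and minimum cut with low energy in bounded-genus radio networks. That framework splits the vertices by degree and classifies the low-degree components by their high-degree neighbors. Few components have three or more such neighbors. The others fall into a small number of groups, and each group is replaced by a short summary. In our setting, the summary of a group is a histogram of the shapes of its members. To keep the histograms much shorter than the graph, we leave a wide gap between the degrees that count as low and those that count as high. The iterated logarithm comes from having to offer $\Theta(1/\epsilon)$ disjoint candidates for this gap.

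Our second result shows that this loss is inherent. The hard instances are trees in which each edge is replaced by many paths of length two. They are built from the type-2 components of~\cite{Cha18}, namely those with exactly two high-degree neighbors.

\begin{restatable}{theorem}{thmlower}\label{thm:lower}
For every $\epsilon\leq 1/256$, there is a property for which every $\epsilon$-tester on planar graphs needs at least $n/\log^{(\lfloor 1/(64\epsilon)\rfloor)}n$ queries for all sufficiently large $n$. This holds even on bipartite 2-outerplanar graphs of treewidth two.
\end{restatable}

The two bounds match up to a constant factor in the number of iterations of the logarithm. Together with~\cite{BKN16}, they show that the complexity jumps from polylogarithmic to almost linear between outerplanar and 2-outerplanar graphs.

\paragraph{Local views.}
The \emph{$r$-disc} of a vertex $v$ is the subgraph induced by the vertices within distance $r$ of $v$, rooted at $v$. The \emph{$r$-disc distribution} of a graph is the distribution of the isomorphism class of the $r$-disc of a uniformly random vertex. In contrast to the algorithmic statement, the combinatorial statement needs no degree bound at all.

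\begin{restatable}{theorem}{thmviews}\label{thm:views}
For every $\epsilon$, there are $r$ and $\delta>0$, depending only on $\epsilon$ and $\cG$, such that the following holds. If the $r$-disc distributions of two $n$-vertex graphs $G,G'\in\cG$ have total variation distance at most $\delta$, then $\dist(G,G')\leq\epsilon n$.
\end{restatable}

This is consistent with \cref{thm:lower}, since a single disc may contain the whole graph.

\paragraph{Isomorphism.}
By combining the degree split with a labeled version of \cref{thm:views}, we save a polynomial factor for isomorphism. Hence isomorphism is no longer a hardest property once degrees are unbounded. It still requires polynomially many queries.

\begin{restatable}{theorem}{thmiso}\label{thm:iso}
For every $\epsilon$, there is $\gamma=\gamma(\epsilon,\cG)>0$ such that isomorphism has an $\epsilon$-tester on $\cG$ with at most $n^{1-\gamma}$ queries for all sufficiently large $n$.
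\end{restatable}

\begin{restatable}{theorem}{thmisolower}\label{thm:isolower}
Every $(1/400)$-tester for isomorphism on planar graphs needs $n^{1/2-o(1)}$ queries, even if one of the two graphs is known in advance.
\end{restatable}

We do not determine the optimal exponent for isomorphism.

\subsection{Additional related work}

Several particular properties of minor-free graphs can be tested with a constant number of queries regardless of the degrees. These include bipartiteness~\cite{CMOS19}, subgraph-freeness~\cite{CS19}, all monotone properties~\cite{EN22}, and Hamiltonicity~\cite{LS21}. Recent work treats one-sided testing in graphs of bounded degeneracy~\cite{LLNR26} and induced subgraphs of outerplanar graphs~\cite{PY26}. Ito~\cite{Ito16} proved that every property is testable on a class of scale-free multigraphs. For isomorphism testing in the adjacency matrix model, see~\cite{FM08,OS18}.

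\section{Tools}\label{sec:tools}

We rely on three tools, none of which is new. The first two are proved in \cref{sec:appendix} in the form that we need.

\subsection{Local clustering}

The following lemma is the random star contraction of~\cite{CHW08,LR15}. What matters for us is that the radius does not depend on the degrees.

\begin{lemma}\label{lem:cluster}
For every $\eta>0$, there are an integer $r$ and a rule that partitions any $G\in\cG$ into connected \emph{clusters}, using independent and identically distributed random strings at the vertices, with the following properties.
\begin{enumerate}
\item The cluster of $v$ lies in the $r$-disc of $v$. It is determined by that disc and its random strings, without reference to vertex names.
\item The expected number of edges between different clusters is at most $\eta|E(G)|$.
\end{enumerate}
\end{lemma}

\subsection{Anonymous matching}

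Let $B$ be a bipartite multigraph whose edges are colored by elements of a totally ordered set, with distinct colors at each vertex. In an \emph{anonymous algorithm} on $B$, the initial state of a vertex consists of its side and its set of incident colors. In each step, a vertex reads the state of its neighbor along each incident color. It then updates its own state by a deterministic rule that is common to all vertices. The algorithm \emph{computes a matching} if the final state of each vertex specifies the color of its matching edge, if it has one. Approximation schemes of this kind were given by {\AA}strand et al.~\cite{APRSU10}.

\begin{lemma}\label{lem:matching}
For every $\beta>0$ and $\Delta$, there is an anonymous algorithm with $L=L(\beta,\Delta)$ steps with the following guarantee. If $B$ has maximum degree at most $\Delta$, has $N$ left vertices, and has a matching of size $\nu$, then the algorithm computes a matching of size at least $\nu-2\beta N$.
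\end{lemma}

Different components of $B$ do not interact, so the guarantee also holds for every union of components.

\subsection{Comparing two distributions}

Diakonikolas et al.~\cite{DGKPP21} determined the sample complexity of closeness testing with small error probability. We use the following consequence of their upper bound.

\begin{lemma}[\cite{DGKPP21}]\label{lem:closeness}
Let $1\leq\Lambda\leq N$. Given $O(N^{2/3}\Lambda^{1/3}/\delta^2)$ samples from each of two distributions on a set of size $N$, one can decide whether they are equal or have total variation distance greater than $\delta$, with error probability at most $2^{-\Lambda}$.
\end{lemma}

We may assume that the test is told only which samples are equal to each other. Indeed, it can give distinct random names in $\{1,\ldots,N\}$ to the distinct values, which amounts to permuting the domain at random.

\section{Graph partitioning}\label{sec:partition}

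Both of our algorithms start from the same partition. Let $G=(V,E)\in\cG$ and $2\leq d<D\leq n$. Define
\[
V_L=\{v:\deg(v)\leq d\},\qquad V_M=\{v:d<\deg(v)\leq D\},\qquad V_H=\{v:\deg(v)>D\}.
\]
One degree query tells us which part contains a vertex. Since $|E|\leq an$, we have $|V_H|\leq 2an/D$. We will give up all edges incident to $V_M$, and we choose the thresholds at random to make this affordable.

\begin{observation}\label{obs:gap}
Let $2\leq d_0<d_1<\cdots<d_k\leq n$, and let $(d,D)=(d_i,d_{i+1})$ for a uniformly random $i\in\{0,\ldots,k-1\}$. The expected number of edges incident to $V_M$ is at most $2an/k$.
\end{observation}
\begin{proof}
Each vertex lies in $V_M$ for at most one value of $i$, and the degrees sum to at most $2an$.
\end{proof}

Suppose that $V_L$ is partitioned into connected sets, which we call \emph{pieces}. For a piece $S$, let $N_H(S)$ be the set of vertices of $V_H$ with a neighbor in $S$. In a bounded-genus graph, the Euler formula argument of~\cite[Section~3]{Cha18} shows that $O(|V_H|)$ pieces have $|N_H(S)|\geq3$, and that $O(|V_H|)$ pairs occur as $N_H(S)$. As noted there, the first bound fails for general minor-closed classes. We only need to count the distinct sets $N_H(S)$, and this can be done in any $\cG$ by an argument known from kernelization~\cite{Gaj17}.

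\begin{lemma}\label{lem:attach}
The number of distinct sets $N_H(S)$ is at most $(a+2^a)|V_H|+1$.
\end{lemma}
\begin{proof}
We build a graph $G_H$ on $V_H$, starting with no edges and processing the pieces one by one. If $N_H(S)$ contains two vertices that are not yet adjacent in $G_H$, then we join one such pair. Each edge is realized by a path through its own piece, so $G_H$ is a minor of $G$. Thus at most $a|V_H|$ pieces create an edge. For every other piece, $N_H(S)$ is empty or a clique of $G_H$. Order $V_H$ so that each vertex has at most $a$ later neighbors in $G_H$. Each vertex is then the first vertex of at most $2^a$ cliques.
\end{proof}

Two pieces $S$ and $S'$ have the same \emph{type} if there is an isomorphism from $G[S]$ to $G[S']$ that maps each vertex to a vertex with exactly the same neighbors in $V_H$. A type therefore records the names of these neighbors.

\begin{lemma}\label{lem:types}
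If every piece has at most $s$ vertices, then the number of types is at most
\[
K=\bigl(2a(a+2^a)+1\bigr)\cdot\frac nD\cdot s\,2^{s^2(d+1)}.
\]
\end{lemma}
\begin{proof}
We have $|N_H(S)|\leq sd$. Given $N_H(S)$ and $|S|$, the type is specified by at most $s^2$ bits for the edges inside $S$ and $s^2d$ bits for the edges to $N_H(S)$. The bound follows from \cref{lem:attach}, as $|V_H|\leq2an/D$ and $1\leq n/D$.
\end{proof}

\section{Arbitrary properties}\label{sec:upper}

We now prove \cref{thm:upper}. The plan is to delete a few edges so that the remaining graph is described by the number of pieces of each type. If $D$ is much larger than $d$, then there are $o(n)$ types, and these numbers can be estimated by sampling.

\paragraph{Parameters.}
Let $k=\lceil200a/\epsilon\rceil$ and $d_i=\log^{(2(k-i))}n$ for $0\leq i\leq k$. Choose $(d,D)$ as in \cref{obs:gap}, so that $D=2^{2^d}$. Apply \cref{lem:cluster} to $G[V_L]$ with $\eta=\epsilon/(100a)$, and let $r$ be the resulting radius. We take the clusters as the pieces. Each piece has at most $s=\lceil d^{r+1}\rceil$ vertices, so the bound of \cref{lem:types} is $K=(n/D)\cdot2^{d^{O(r)}}$. Here $r$ is fixed, $D$ is doubly exponential in $d$, and $d\geq d_0$ tends to infinity with $n$. Consequently, for any fixed $j$ and all sufficiently large $n$,
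\begin{equation}\label{eq:small}
K\,d^{\,j}\leq n/\sqrt D\leq n/d_0 .
\end{equation}

\paragraph{The graph $G^\star$.}
Let $G^\star$ be the subgraph of $G$ that keeps the edges inside the pieces and the edges between $V_L$ and $V_H$.

\begin{lemma}\label{lem:gstar}
For sufficiently large $n$, we have $\Ex[\dist(G,G^\star)]\leq3\epsilon n/100$.
\end{lemma}
\begin{proof}
A deleted edge is incident to $V_M$, joins two pieces, or lies inside $V_H$. The expected numbers of such edges are at most $2an/k$, $\eta an$, and $2a^2n/d_0$, respectively. Each is at most $\epsilon n/100$.
\end{proof}

\subsection{Learning \texorpdfstring{$G^\star$}{G*}}

\begin{lemma}\label{lem:learn}
For sufficiently large $n$, we can output a graph $\hat G$ with $\Ex[\dist(G^\star,\hat G)]\leq2\epsilon n/100$ using at most $n/d_0$ queries.
\end{lemma}
\begin{proof}
Fix the thresholds and the random strings of the clustering. For a type $\tau$, let $|\tau|$ be the number of vertices in a piece of that type, and let $n_\tau$ be the number of such pieces. A uniformly random vertex lies in a piece of type $\tau$ with probability $p_\tau=n_\tau|\tau|/n$.

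Sample $N=\lceil K(100d/\epsilon)^2\rceil$ independent uniform vertices. For each sample $v\in V_L$, explore the $r$-disc of $v$ in $G[V_L]$. For every vertex of the disc, query all its neighbors in $G$ and their degrees. This takes at most $3sd$ queries per sample and reveals the piece of $v$ and its type. By \eqref{eq:small}, the total $3sdN$ is at most $n/d_0$.

Let $\hat p_\tau$ be the fraction of the samples that lie in a piece of type $\tau$. Its variance is at most $p_\tau/N$, so the Cauchy--Schwarz inequality gives
\[
\Ex\Bigl[\sum_\tau|\hat p_\tau-p_\tau|\Bigr]\leq\sum_\tau\sqrt{p_\tau/N}\leq\sqrt{K/N}\leq\frac{\epsilon}{100d}.
\]
To build $\hat G$, start with the vertices of $V_H$ named in the observed types. For each observed type $\tau$, add $\hat n_\tau=\lfloor\hat p_\tau n/|\tau|\rfloor$ new pieces of that type, with their edges to $V_H$.

Align $G^\star$ and $\hat G$ by the identity on their common vertices of $V_H$, and by pairing $\min\{n_\tau,\hat n_\tau\}$ pieces of each type. Every edge that is not preserved is incident to an unpaired piece, and a piece of type $\tau$ is incident to at most $d|\tau|$ edges. Hence
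\[
\dist(G^\star,\hat G)\leq d\sum_\tau|\tau|\,|n_\tau-\hat n_\tau|\leq dn\sum_\tau|\hat p_\tau-p_\tau|+dKs.
\]
The first term has expectation at most $\epsilon n/100$. The second is at most $\epsilon n/100$ by \eqref{eq:small}.
\end{proof}

\thmupper*
\begin{proof}
By \cref{lem:gstar,lem:learn}, we have $\Ex[\dist(G,\hat G)]\leq\epsilon n/20$. By Markov's inequality, $\dist(G,\hat G)\leq\epsilon n/3$ with probability at least $0.85$. The number of queries is at most $n/\log^{(2k)}n$, and $2k\leq402a/\epsilon$. To test $\cP$, accept if and only if some $n$-vertex graph in $\cP$ is within distance $\epsilon n/3$ of $\hat G$. By the triangle inequality, the answer is correct whenever $\dist(G,\hat G)\leq\epsilon n/3$.
\end{proof}

\section{Isomorphism}\label{sec:iso}

This section proves \cref{thm:views,thm:iso}. We allow vertices to carry labels from an arbitrary set, and isomorphisms of discs must then respect the labels. In the tester, the label of a low-degree vertex will be its set of high-degree neighbors.

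\subsection{Local views}

Suppose that $G$ and $G'$ have similar disc distributions, and apply \cref{lem:cluster} to both. Each shape of cluster then has about the same \emph{expected} count in the two graphs. For unlabeled graphs of bounded degree, these counts are concentrated, and one can simply pair up the clusters~\cite{NS13}. We have no concentration, since a cluster may be huge and its shape may be rare. The expectations only give a fractional alignment, and the main task is to round it.

A \emph{tile} $\phi$ is an isomorphism from an induced subgraph of $G$ to an induced subgraph of $G'$ that preserves labels and satisfies $\deg_G(v)=\deg_{G'}(\phi(v))$ for all $v\in\dom\phi$. It \emph{contains} the vertices of its domain and its image. We write $|\phi|$ and $e(\phi)$ for the numbers of vertices and edges of $G[\dom\phi]$. A \emph{fractional alignment} gives each tile a weight $\lambda_\phi\geq0$ so that, for each vertex of either graph, the tiles containing it have total weight at most $1$.

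\begin{lemma}\label{lem:round}
For every $\epsilon>0$, there is $\eta>0$ with the following property. Suppose that two labeled $n$-vertex graphs $G,G'\in\cG$ have a fractional alignment with
\[
\sum_\phi\lambda_\phi|\phi|\geq n-\eta n
\qquad\text{and}\qquad
\sum_\phi\lambda_\phi e(\phi)\geq|E(G)|-\eta n.
\]
Then they have a label-preserving alignment that is defined on all but $\epsilon n$ vertices of $G$ and preserves all but $\epsilon n$ edges of $G$.
\end{lemma}
\begin{proof}
Let $\beta=\min\{1,\epsilon\}/(16a+8)$. Choose an integer $q$ so large that, with $\Delta=\lfloor(1+\beta)q\rfloor$, a Poisson variable $X$ of mean $q$ satisfies $\Pr[1+X>\Delta]\leq\beta/2$. Let $L=L(\beta,\Delta)$ be as in \cref{lem:matching}. We choose $\eta<1/3$ at the end.

Independently for each tile $\phi$, take a Poisson number of \emph{copies} of $\phi$ with mean $q\lambda_\phi$, and order all copies arbitrarily. Form a bipartite multigraph $B$ with left side $V(G)$ and right side $V(G')$. For each copy of a tile $\phi$ and each $v\in\dom\phi$, it has an edge between $v$ and $\phi(v)$ whose color is that copy. The colors at each vertex are distinct.

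Call a vertex \emph{overloaded} if its degree in $B$ exceeds $\Delta$. Let $B_0$ result from deleting all edges at overloaded vertices, and run the algorithm of \cref{lem:matching} on $B_0$. The matching is a label-preserving alignment $\psi$. We show that it covers most vertices, and that it usually matches adjacent vertices through the same tile.

\paragraph{Most vertices are matched.}
Give a vertex of degree $j$ in $G$ or $G'$ the weight $j+1$. The total weight of $V(G)$ is $\omega=2|E(G)|+n\leq(2a+1)n$. The two ends of an edge of $B$ have equal weights, and we give the edge that weight. The expected total edge weight of $B$ is at least
\[
q\sum_\phi\lambda_\phi\bigl(2e(\phi)+|\phi|\bigr)\geq q(\omega-3\eta n).
\]
The degree of a vertex $u$ in $B$ is Poisson with mean at most $q$. If $\phi$ contains $u$ and has $Y$ copies, then the size-bias identity for Poisson variables gives
\[
\Ex\bigl[Y\cdot\mathbf 1\{u\text{ is overloaded}\}\bigr]\leq q\lambda_\phi\Pr[1+X>\Delta]\leq q\lambda_\phi\beta/2 .
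\]
So the expected edge weight of $B_0$ is at least $(1-\beta)q(\omega-3\eta n)$. By K\H{o}nig's edge coloring theorem, $B_0$ is a union of $\Delta$ matchings. Its heaviest matching therefore has expected weight at least $(1-2\beta)(\omega-3\eta n)$.

The vertices of any given weight form a union of components of $B_0$. Applying \cref{lem:matching} to each of these unions, we see that the weight of $\psi$ is within $2\beta\omega$ of the maximum. Thus the unmatched vertices of $G$ have expected total weight at most
\begin{equation}\label{eq:unmatched}
4\beta\omega+3\eta n\leq\epsilon n/2+3\eta n.
\end{equation}

\paragraph{Most edges are preserved.}
View the computation of $\psi$ as a process on $B$ with $L+1$ steps. An overloaded vertex stays in a single special state throughout. Every other vertex starts with its side and its set of colors in $B$, and keeps this information in all later states. It uses the first step to discard the colors that lead to overloaded vertices, and then runs the matching algorithm. Let $Z_i$ be the set of edges of $G$ and $G'$ whose two ends are in different states after $i$ steps.

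For each edge in $Z_0$, some copy contains exactly one of its ends. The number of edges leaving the domain of a tile $\phi$ is $\sum_{v\in\dom\phi}\deg_G(v)-2e(\phi)$. The same number leave its image, since tiles preserve degrees. Therefore,
\[
\Ex|Z_0|\leq2q\sum_\phi\lambda_\phi\Bigl(\sum_{v\in\dom\phi}\deg_G(v)-2e(\phi)\Bigr)
\leq2q\bigl(2|E(G)|-2(|E(G)|-\eta n)\bigr)=4q\eta n.
\]

Now let $f\in Z_{i+1}\setminus Z_i$. The ends of $f$ are not overloaded and have the same set of colors. Each of these colors is a copy containing both ends, so it carries $f$ to an edge of the other graph. One of these edges lies in $Z_i$, as otherwise the two ends of $f$ would read the same states and make the same update. Conversely, an edge in $Z_i$ has an end that is not overloaded, so it arises in this way from at most $\Delta$ edges $f$. Hence $|Z_{i+1}|\leq(1+\Delta)|Z_i|$, and
\begin{equation}\label{eq:disagree}
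\Ex|Z_{L+1}|\leq4q(1+\Delta)^{L+1}\eta n.
\end{equation}

If an edge of $G$ has a matched end and is not in $Z_{L+1}$, then both its ends are matched through the same copy, so it is preserved. The number of unmatched vertices of $G$ plus the number of its edges that are not preserved is thus, in expectation, at most the sum of \eqref{eq:unmatched} and \eqref{eq:disagree}. Since $q$, $\Delta$, and $L$ do not depend on $\eta$, this sum is at most $\epsilon n$ for small enough $\eta$. Some outcome is at most the expectation.
\end{proof}

\begin{lemma}\label{lem:labeled}
For every $\epsilon>0$, there are $r$ and $\delta>0$ with the following property. Suppose that the $r$-disc distributions of two labeled $n$-vertex graphs $G,G'\in\cG$ have total variation distance at most $\delta$. Then there is a label-preserving alignment that, in each of the two graphs, matches all but $\epsilon n$ vertices and preserves all but $\epsilon n$ edges.
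\end{lemma}
\begin{proof}
Take $\eta\leq\epsilon/2$ from \cref{lem:round} applied to $\epsilon/2$, and let $\delta=\eta/(2a)$. Apply \cref{lem:cluster} with parameter $\delta$ to both graphs, and let $r$ be its radius plus one. The \emph{shape} of a cluster is the isomorphism class of the subgraph it induces, where each vertex is marked with its label and its degree in the whole graph. For a shape $\tau$, write $|\tau|$ and $e(\tau)\leq a|\tau|$ for its numbers of vertices and edges.

For $F\subseteq V(G)$, let $p(F)$ be the probability that $F$ is a cluster. Let $\mu(\tau)$ be the sum of $p(F)$ over all $F$ of shape $\tau$, and define $p'$ and $\mu'$ likewise for $G'$. The cluster of a uniformly random vertex of $G$ has shape $\tau$ with probability $|\tau|\mu(\tau)/n$. In both graphs, this shape is the same randomized function of the $r$-disc. Applying such a function cannot increase total variation distance, so
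\begin{equation}\label{eq:shapes}
\sum_\tau|\tau|\min\{\mu(\tau),\mu'(\tau)\}\geq n-\delta n.
\end{equation}

For every pair $(F,F')$ of possible clusters of $G$ and $G'$ with the same shape $\tau$, choose one tile from $F$ to $F'$ and give it weight
\[
\frac{p(F)\,p'(F')}{\max\{\mu(\tau),\mu'(\tau)\}}.
\]
The tiles with domain $F$ have total weight at most $p(F)$, and $\sum_{F\ni v}p(F)=1$ for every $v$. The same holds in $G'$, so this is a fractional alignment.

The tiles of shape $\tau$ have total weight $\min\{\mu(\tau),\mu'(\tau)\}$. Thus \eqref{eq:shapes} gives the first hypothesis of \cref{lem:round}. Since $\sum_\tau|\tau|\mu(\tau)=n$, it also gives the second:
\[
\sum_\phi\lambda_\phi e(\phi)\geq\sum_\tau e(\tau)\mu(\tau)-a\delta n\geq(1-\delta)|E(G)|-a\delta n\geq|E(G)|-\eta n.
\]
We obtain an alignment that misses at most $\epsilon n/2$ vertices of each graph and at most $\epsilon n/2$ edges of $G$. By symmetry, $|E(G')|-\eta n\leq\sum_\phi\lambda_\phi e(\phi)\leq|E(G)|$. Hence the alignment misses at most $\epsilon n/2+\eta n\leq\epsilon n$ edges of $G'$.
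\end{proof}

\thmviews*
\begin{proof}
Give all vertices the same label and apply \cref{lem:labeled} with $\epsilon/2$.
\end{proof}

\subsection{The tester}

There are few high-degree vertices, so we can afford a union bound over all ways of pairing them. Trying all correspondences between two small cores is also a feature of the dense-graph testers of Fischer and Matsliah~\cite{FM08}. Once the pairing is fixed, \cref{lem:labeled} reduces the problem to comparing two distributions. Because its radius is independent of the degrees, a polynomial gap between $d$ and $D$ is now enough.

\thmiso*
\begin{proof}
Let $G_1$ and $G_2$ be the inputs, and regard their vertex sets as disjoint. Take $r$ and $\delta$ from \cref{lem:labeled} applied to $\epsilon'=\epsilon/(4a+4)$. Let $c=3(r+4)$, $k=\lceil160a/\epsilon\rceil$, and $d_i=n^{c^{i-k}}$ for $0\leq i\leq k$. Choose one pair $(d,D)$ for both graphs as in \cref{obs:gap}, so that $D=d^c$. By Markov's inequality, with probability at least $9/10$, the two graphs together have at most $\epsilon n/4$ edges incident to $V_M$. We call such thresholds \emph{good}.

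Let $G_j^L$ be the spanning subgraph of $G_j$ that keeps only the edges inside $V_L$. Label each vertex of $V_L$ by its set of neighbors in $V_H$, and give all other vertices a special label. A \emph{pairing} is an injective map $\pi$ from a subset of $V_H(G_1)$ to $V_H(G_2)$. To compare labels \emph{under $\pi$}, we identify $u$ with $\pi(u)$ for each $u\in\dom\pi$. There are at most $(n+1)^{2an/D}$ pairings.

\paragraph{Algorithm.}
Set $\Lambda=(2an/D)\log(n+1)+4$, which is at most $2n$ for large $n$. Under any pairing, the labeled $r$-disc distributions of $G_1^L$ and $G_2^L$ are supported on at most $2n$ values in total. From each, draw as many samples as \cref{lem:closeness} requires for $N=2n$. For every pairing between vertices named in the sampled labels, run the test of \cref{lem:closeness} on these same samples. Accept if some run reports that the distributions are equal.

There are $O(n(\log n/D)^{1/3})$ samples, and each costs $O(d^{r+2})$ queries. As $D^{1/3}=d^{r+4}$, the total is $O(n\log^{1/3}n/d^2)$. For large $n$, this is at most $n/d_0=n^{1-\gamma}$, where $\gamma=c^{-k}$.

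\paragraph{Isomorphic inputs.}
An isomorphism restricts to a pairing $\pi$ under which the two distributions are equal. Let $\pi'$ keep those pairs of $\pi$ in which both vertices are named in the samples. Two samples are equal under $\pi'$ if and only if they are equal under $\pi$. So the run for $\pi'$ reports equality with probability at least $1-2^{-\Lambda}\geq15/16$.

\paragraph{Distant inputs.}
Assume that $\dist(G_1,G_2)>\epsilon n$ and the thresholds are good. We claim that the two distributions have total variation distance greater than $\delta$ under every pairing $\pi$.

Suppose not. Take the alignment of $G_1^L$ and $G_2^L$ from \cref{lem:labeled}, restrict it to $V_L$, and combine it with $\pi$. Since labels are preserved, so is every edge between $V_H$ and a matched vertex of $V_L$, in both graphs. An edge that is not preserved is therefore incident to $V_M$, or lies inside $V_L$, or lies in the subgraph induced by $V_H$ and the unmatched vertices of $V_L$. In each graph, that subgraph has at most $a(2an/D+\epsilon'n)$ edges. For large $n$, we obtain the contradiction
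\[
\dist(G_1,G_2)\leq\epsilon n/4+2\epsilon'n+2a(2an/D+\epsilon'n)\leq\epsilon n.
\]

By the claim and a union bound over all pairings, some run reports equality with probability at most $(n+1)^{2an/D}2^{-\Lambda}=1/16$. The total error probability is at most $1/10+1/16<1/3$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

We prove \cref{thm:lower,thm:isolower} with one construction, which encodes a tree with labeled leaves as an unlabeled planar graph. Each level of the tree receives the same number of graph edges. As a result, moving any subtree to a new parent costs an amount proportional to its number of leaves.

\paragraph{The graphs $G_x$.}
Let $h\geq2$, $\kappa\geq1$, and $b_1,\ldots,b_h\geq4$ be integers, and let $W=4^\kappa$. Let $T$ be the rooted tree with its root at level $h$ and its leaves at level $0$, in which each node at level $i\geq1$ has $b_i$ children. A node at level $i$ has $m_i=b_1\cdots b_i$ leaves below it, where $m_0=1$. Write $M=m_h$. For a labeling $x$ of the leaves by $\{1,\ldots,\kappa\}$, we define $G_x$ as follows.
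\begin{itemize}
\item Each node of $T$ at a level $i\geq1$ is a \emph{hub} of level $i$ and \emph{weight} $Wm_i$. It has the same parent as in $T$.
\item Each leaf $\ell$ with $x(\ell)=j$ is replaced by $W/4^j$ hubs of level $0$ and weight $4^j$. Their parent is the parent of $\ell$.
\item Each non-root hub $v$, of weight $w(v)$, is joined to its parent by $w(v)$ paths of length two. Their middle vertices are new, and are called the \emph{connectors} of $v$.
\end{itemize}
There are no other edges. The graph is bipartite and has treewidth two. It can be drawn with all hubs on the outer face, so it is 2-outerplanar.

We reserve $W$ connectors and $W/4$ potential hubs for each leaf, and leave the unused hubs isolated. This takes at most $(h+1)WM$ vertices, and we add isolated vertices to reach any larger order $n$. With these vertex names fixed, only the adjacency lists of the vertices reserved for $\ell$ depend on $x(\ell)$. Hence \emph{each query to $G_x$ can be answered by reading one label of $x$}.

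The \emph{agreement} $\agr(x,y)$ of two labelings is the maximum, over the automorphisms $\sigma$ of the rooted tree $T$, of the number of leaves $\ell$ with $x(\ell)=y(\sigma(\ell))$.

\begin{lemma}\label{lem:rigid}
For any labelings $x$ and $y$, we have $\dist(G_x,G_y)\geq W(M-\agr(x,y))/8$.
\end{lemma}
\begin{proof}
Let $z=\dist(G_x,G_y)$ be attained by a bijection $\psi$. We may assume that $z<WM/8$. Call a pair $uv$ an \emph{error} if exactly one of $uv\in E(G_x)$ and $\psi(u)\psi(v)\in E(G_y)$ holds. There are $z$ errors.

The nonzero degrees are $2$ for connectors, $4^j$ for hubs of level $0$, $2Wm_i$ for hubs of level $1\leq i<h$, and $WM$ for the root. Any two of these values differ by a factor of at least two. In particular, $\psi$ maps the root to the root.

A non-root hub $v$ of $G_x$ is \emph{damaged} if at least $w(v)/4$ errors have an end at $v$ or at a connector of $v$. Each error is counted for at most two hubs, so the damaged hubs have total weight at most $8z$. A hub is \emph{intact} if neither it nor any of its ancestors is damaged. The level-$0$ hubs at or below a hub $v$ have total weight $w(v)$. Thus the intact level-$0$ hubs have total weight at least $WM-8z$.

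Let $v$ be an intact hub with parent $u$. The degrees of $v$ and $\psi(v)$ differ by less than $\deg(v)/4$, so they are equal. Hence $\psi(v)$ is a hub of the same level and weight as $v$, and the same is true for $u$. Some connector of $v$ is in no error, so $\psi(u)$ and $\psi(v)$ have a common neighbor. It follows that $\psi(u)$ is the parent of $\psi(v)$. On the intact hubs of level at least $1$, the map $\psi$ is therefore an embedding of a rooted subtree. It extends to an automorphism $\sigma$ of the tree formed by the non-leaf nodes of $T$.

For a node $u$ of level $1$, let $x_{u,j}$ be the number of its children with label $j$ in $x$, and define $y_{u,j}$ likewise. The intact hubs of weight $4^j$ with parent $u$ are mapped injectively to hubs of weight $4^j$ with parent $\sigma(u)$. Their total weight is thus at most $W\min\{x_{u,j},y_{\sigma(u),j}\}$. Extending $\sigma$ to the leaves by pairing equal labels wherever possible, we get
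\[
\agr(x,y)\geq\sum_{u,j}\min\{x_{u,j},y_{\sigma(u),j}\}\geq M-8z/W.\qedhere
\]
\end{proof}

The next lemma shows that the branching can grow exponentially from each level to the next without creating too much symmetry.

\begin{lemma}\label{lem:count}
Suppose that $\log b_i\leq tm_{i-1}$ for all $i$ and $\kappa\geq2^{4(ht+2)}$. For a fixed labeling $x$ and a uniformly random labeling $y$, we have $\Pr[\agr(x,y)\geq M/2]\leq2^{-M}\kappa^{-M/4}$.
\end{lemma}
\begin{proof}
The number of automorphisms of $T$ is
\[
\prod_{i=1}^h(b_i!)^{M/m_i}\leq\prod_{i=1}^hb_i^{M/m_{i-1}}\leq2^{htM}.
\]
A fixed automorphism yields at least $M/2$ agreeing leaves with probability at most $2^M\kappa^{-M/2}$. A union bound completes the proof.
\end{proof}

\paragraph{Parameters.}
Fix $h\geq3$ and let $n$ be large. Set $t=\lceil\log^{(h)}n\rceil\geq2$ and $\kappa=2^{4(ht+2)}$. Then $\kappa\leq\poly(\log\log n)$, so $W=n^{o(1)}$. Let $M$ be the largest power of two with $(h+1)WM\leq n$. Then $M\geq4^h$ and
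\begin{equation}\label{eq:size}
WM>\frac{n}{2(h+1)}.
\end{equation}
Define $m_0=1$, $m_i=\min\{2^{tm_{i-1}},\,M/4^{h-i}\}$, and $b_i=m_i/m_{i-1}$. Both terms of the minimum are powers of two and are at least $4m_{i-1}$. So $b_i$ is an integer with $4\leq b_i\leq2^{tm_{i-1}}$.

We check that $m_h=M$. If the second term attains the minimum for some $i$, then it does so for all larger $i$. If it never does, then $\log^{(h)}m_h\geq t$, which gives the contradiction $m_h\geq n$. Thus the construction yields $n$-vertex graphs, and \cref{lem:count} applies to them.

To obtain a hard property, we follow Goldreich, Goldwasser, and Ron~\cite{GGR98} and use a small set of inputs that looks uniform to any algorithm with few queries.

\thmlower*
\begin{proof}
Use the above parameters with $h=\lfloor1/(32\epsilon)\rfloor-1\geq7$. Identify the labels with the elements of the field $\mathbb F_\kappa$. Choose a vector $c_\ell\in\mathbb F_\kappa^{M/4}$ for each leaf $\ell$ so that any $M/8$ of these vectors are linearly independent. A greedy choice works, since each step excludes at most $2^M\kappa^{M/8-1}<\kappa^{M/4}$ vectors. For $u\in\mathbb F_\kappa^{M/4}$, let $x_u(\ell)=\langle c_\ell,u\rangle$. If $u$ is uniform, then any $M/8$ labels of $x_u$ are independent and uniform. Let the $n$-vertex members of $\cP$ be the graphs isomorphic to some $G_{x_u}$.

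Let $y$ be a uniformly random labeling. By \cref{lem:count} and a union bound, with probability at least $1-2^{-M}$ we have $\agr(x_u,y)<M/2$ for all $u$. In that case, \cref{lem:rigid} and \eqref{eq:size} give
\[
\dist(G_{x_u},G_y)>\frac{WM}{16}>\frac{n}{32(h+1)}\geq\epsilon n
\]
for all $u$, so $G_y$ is $\epsilon$-far from $\cP$.

A tester must therefore accept $G_y$ with probability at most $1/3+2^{-M}$, and must accept $G_{x_u}$ for uniform $u$ with probability at least $2/3$. An adaptive algorithm that reads at most $M/8$ labels sees the same distribution of answers in both cases. Hence the tester makes more than $M/8>n/(16(h+1)W)$ queries.

Finally, let $\theta=\log^{(h)}n$. Then $\log\log W=4ht+9\leq4h(\theta+1)+9$, whereas $\log\log(\log^{(h-3)}n)=2^\theta$. So $16(h+1)W\leq\log^{(h-3)}n$ for large $n$. The theorem follows because $h-3\geq\lfloor1/(64\epsilon)\rfloor$.
\end{proof}

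\thmisolower*
\begin{proof}
Use the above parameters with $h=3$. For large $n$, we have $m_1=2^t$ and $m_2=2^{t2^t}$, so $\log n\leq m_2\leq n^{o(1)}$. The root has $b=b_3=n^{1-o(1)}$ children, and we call their subtrees \emph{blocks}.

By \cref{lem:count} applied to a block, two independent uniform labelings of a block have agreement at least $m_2/2$ with probability at most $2^{-3m_2}\leq n^{-3}$. Hence there are labelings $z_1,\ldots,z_b$ of a block whose pairwise agreements are less than $m_2/2$. Let $x$ place $z_i$ on the $i$th block. The known graph is $G_x$, and the unknown graph is $G_y$, where $y$ is drawn in one of two ways.
\begin{itemize}
\item The labelings $z_1,\ldots,z_b$ are placed on the blocks in a uniformly random order. Then $G_y$ is isomorphic to $G_x$.
\item Each block independently receives a uniformly random $z_i$. The expected number of unused labelings is $(1/e-o(1))b$. By the bounded differences inequality, at least $b/3$ are unused with probability $1-o(1)$. Under any automorphism, a block of $x$ with an unused labeling disagrees with $y$ on more than half of its leaves. Then $M-\agr(x,y)>M/6$, and \cref{lem:rigid} and \eqref{eq:size} give $\dist(G_x,G_y)>WM/48>n/400$.
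\end{itemize}
An algorithm with $q$ queries inspects at most $q$ blocks. Their labelings are sampled without replacement in the first case and with replacement in the second. The two distributions of answers thus have total variation distance at most $q^2/b$, and a tester needs $q=\Omega(\sqrt b)=n^{1/2-o(1)}$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ALT21} S.~Assadi, S.~C. Liu, and R.~E. Tarjan. An auction algorithm for bipartite matching in streaming and massively parallel computation models. In \emph{SOSA}, 2021.
\bibitem{APRSU10} M.~{\AA}strand, V.~Polishchuk, J.~Rybicki, J.~Suomela, and J.~Uitto. Local algorithms in (weakly) coloured graphs. arXiv preprint, 2010.
\bibitem{BKN16} J.~Babu, A.~Khoury, and I.~Newman. Every property of outerplanar graphs is testable. In \emph{APPROX/RANDOM}, 2016.
\bibitem{BKS22} S.~Basu, A.~Kumar, and C.~Seshadhri. The complexity of testing all properties of planar graphs, and the role of isomorphism. In \emph{SODA}, 2022.
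\bibitem{BSS10} I.~Benjamini, O.~Schramm, and A.~Shapira. Every minor-closed property of sparse graphs is testable. \emph{Adv. Math.}, 2010.
\bibitem{Cha18} Y.-J. Chang. The energy complexity of diameter and minimum cut computation in bounded-genus networks. arXiv preprint, 2018.
\bibitem{CMOS19} A.~Czumaj, M.~Monemizadeh, K.~Onak, and C.~Sohler. Planar graphs: Random walks and bipartiteness testing. \emph{Random Struct. Algorithms}, 2019.
\bibitem{CS19} A.~Czumaj and C.~Sohler. A characterization of graph properties testable for general planar graphs with one-sided error (it's all about forbidden subgraphs). In \emph{FOCS}, 2019.
\bibitem{CHW08} A.~Czygrinow, M.~Ha\'n\'ckowiak, and W.~Wawrzyniak. Fast distributed approximations in planar graphs. In \emph{DISC}, 2008.
\bibitem{DGS86} G.~Demange, D.~Gale, and M.~Sotomayor. Multi-item auctions. \emph{J. Political Economy}, 1986.
\bibitem{DGKPP21} I.~Diakonikolas, T.~Gouleakis, D.~M. Kane, J.~Peebles, and E.~Price. Optimal testing of discrete distributions with high probability. In \emph{STOC}, 2021.
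\bibitem{EN22} L.~Esperet and S.~Norin. Testability and local certification of monotone properties in minor-closed classes. In \emph{ICALP}, 2022.
\bibitem{FM08} E.~Fischer and A.~Matsliah. Testing graph isomorphism. \emph{SIAM J. Comput.}, 2008.
\bibitem{Gaj17} J.~Gajarsk\'y, P.~Hlin\v{e}n\'y, J.~Obdr\v{z}\'alek, S.~Ordyniak, F.~Reidl, P.~Rossmanith, F.~S\'anchez Villaamil, and S.~Sikdar. Kernelization using structural parameters on sparse graph classes. \emph{J. Comput. Syst. Sci.}, 2017.
\bibitem{GGR98} O.~Goldreich, S.~Goldwasser, and D.~Ron. Property testing and its connection to learning and approximation. \emph{J. ACM}, 1998.
\bibitem{GR02} O.~Goldreich and D.~Ron. Property testing in bounded degree graphs. \emph{Algorithmica}, 2002.
\bibitem{HKNO09} A.~Hassidim, J.~A. Kelner, H.~N. Nguyen, and K.~Onak. Local graph partitions for approximation and testing. In \emph{FOCS}, 2009.
\bibitem{Ito16} H.~Ito. Every property is testable on a natural class of scale-free multigraphs. In \emph{ESA}, 2016.
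\bibitem{KSS21} A.~Kumar, C.~Seshadhri, and A.~Stolman. Random walks and forbidden minors III: $\poly(d/\epsilon)$-time partition oracles for minor-free graph classes. In \emph{FOCS}, 2021.
\bibitem{KY14} M.~Kusumoto and Y.~Yoshida. Testing forest-isomorphism in the adjacency list model. In \emph{ICALP}, 2014.
\bibitem{LLNR26} O.~Lachish, A.~Levi, I.~Newman, and F.~Reidl. A characterization of one-sided error testable graph properties in bounded degeneracy graphs. arXiv:2604.04466, 2026.
\bibitem{LR15} R.~Levi and D.~Ron. A quasi-polynomial time partition oracle for graphs with an excluded minor. \emph{ACM Trans. Algorithms}, 2015.
\bibitem{LS21} R.~Levi and N.~Shoshan. Testing Hamiltonicity (and other problems) in minor-free graphs. In \emph{APPROX/RANDOM}, 2021.
\bibitem{Mad67} W.~Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. \emph{Math. Ann.}, 1967.
\bibitem{NS13} I.~Newman and C.~Sohler. Every property of hyperfinite graphs is testable. \emph{SIAM J. Comput.}, 2013.
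\bibitem{OS18} K.~Onak and X.~Sun. The query complexity of graph isomorphism: Bypassing distribution testing lower bounds. In \emph{STOC}, 2018.
\bibitem{PR02} M.~Parnas and D.~Ron. Testing the diameter of graphs. \emph{Random Struct. Algorithms}, 2002.
\bibitem{PY26} P.~Peng and K.~Yu. Testing induced-subgraph freeness in outerplanar graphs under the random-neighbor oracle. arXiv:2609.39656, 2026.
\end{thebibliography}

\appendix

\section{Algorithms for clustering and matching}\label{sec:appendix}

\begin{proof}[Proof of \cref{lem:cluster}]
The random string of a vertex encodes a uniform priority in $[0,1]$ and a sequence of fair coins. Priorities are distinct with probability one. The \emph{leader} of a cluster is its vertex of highest priority.

Start with singleton clusters and repeat the following round. Each cluster that has an adjacent cluster selects one with which it shares the most edges, breaking ties by the priorities of the leaders. Each cluster then reads a fresh coin of its leader. If a cluster shows tails and the cluster it selected shows heads, then it merges into the selected cluster.

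Suppose that $Y$ edges join different clusters before a round. Contracting the clusters gives a minor of $G$, which has an orientation with outdegree at most $a$. Hence the numbers of edges that the clusters share with their selections sum to at least $Y/a$. Each selection is carried out with probability $1/4$, and no pair of clusters is merged in both directions. The expected number of edges between clusters after the round is thus at most $(1-1/(4a))Y$. So $R=O(a\log(2+1/\eta))$ rounds give the second property.

Each new cluster is a star of old clusters, so after $i$ rounds every cluster is connected and has diameter at most $3^i-1$. The cluster of $v$ after round $i+1$ is determined by the edges, random strings, and round-$i$ clusters of the vertices within distance $O(3^i)$ of $v$. By induction, the first property holds with $r=O(3^R)$.
\end{proof}

\begin{proof}[Proof of \cref{lem:matching}]
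We run an ascending auction, as in~\cite{DGS86,ALT21}. Let $J=\lceil1/\beta\rceil$. Each right vertex has an integer \emph{price}, initially zero, and the matching is initially empty. A left vertex is \emph{active} if it is unmatched and has a neighbor of price less than $J$.

In each round, every active vertex proposes along an edge to a neighbor of minimum price, breaking ties by the smallest color. A right vertex that receives proposals accepts the one of smallest color, releases its previous partner if it has one, and raises its price by one. We run $R=\lceil J\Delta/\beta\rceil$ rounds. This is an anonymous algorithm with $2R+1$ steps.

Prices never decrease and never exceed $J$. A right vertex is matched exactly when its price is positive, so the prices sum to at most $JN$. The number of active vertices never increases, since a vertex can become active only when an active vertex takes its partner. A round with $A$ active vertices raises the total price by at least $A/\Delta$. Therefore, at most $JN\Delta/R\leq\beta N$ vertices are active at the end.

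Give each right vertex of final price $p$ the value $p/J$. Give each left vertex the value $1-p/J$, where $p$ is the minimum final price among its neighbors, or the value zero if it is isolated. The values are nonnegative, and those at the two ends of any edge sum to at least $1$. So all values together sum to at least $\nu$.

The partner of a matched left vertex was a cheapest neighbor when it was chosen, and its price has since risen by exactly one. Each matched pair thus has total value at most $1+1/J$. An active vertex has value at most $1$, and every other unmatched vertex has value zero. If the computed matching has size $\nu'$, then
\[
\nu\leq(1+1/J)\nu'+\beta N\leq\nu'+2\beta N.\qedhere
\]
\end{proof}

\end{document}
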